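\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{corollary}[defn]{Corollary}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Riem}{\mathcal{R}}
\newcommand{\psc}{\mathrm{psc}}
\newcommand{\pRc}{\mathrm{pRc}}
\newcommand{\nnRc}{\mathrm{nnRc}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the difference between the spaces of Ricci-positive and scalar-positive metrics}
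\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W_g^4=\sharp^g(S^2\times S^2)$. We prove that for all large $g$, the inclusion of the space of Ricci positive metrics on $W_g^4$ into the space of metrics of positive scalar curvature is not a weak homotopy equivalence. There is in fact a smooth $W_g^4$-bundle over a closed manifold which has a fibrewise metric of positive scalar curvature, but no fibrewise metric of nonnegative Ricci curvature. Both statements hold for $N\sharp W_g^4$ and large $g$ whenever $N$ is a closed simply connected $4$-manifold which is not spin or has signature zero.
\end{abstract}
\maketitle

\section{Introduction}

For a closed smooth manifold $M$, write $\Riem(M)$ for its space of Riemannian metrics, with the $C^\infty$-topology. The conditions of positive scalar curvature (psc), positive Ricci curvature and nonnegative Ricci curvature define subspaces $\Riem^{\psc}(M)$, $\Riem^{\pRc}(M)$ and $\Riem^{\nnRc}(M)$. This paper is about the inclusion
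\begin{equation}\label{eq:inclusion}
\Riem^{\pRc}(M)\longrightarrow \Riem^{\psc}(M).
\end{equation}

Positive Ricci curvature restricts the fundamental group much more than positive scalar curvature does. It is an old question whether topology can tell the two conditions apart on \emph{simply connected} manifolds. In its basic form, the question is whether the source of \eqref{eq:inclusion} can be empty when the target is not. For families of metrics, the question is whether \eqref{eq:inclusion} can fail to be a weak homotopy equivalence. We answer the second question.

Both spaces are known to have a rich topology. For $\Riem^{\psc}(M)$, see \cite{BERW}. For $\Riem^{\pRc}(M)$, Wraith \cite{Wraith} found infinitely many path components on certain homotopy spheres, and Crowley, Schick and Steimle \cite{CSS} found $2$-torsion in higher homotopy groups. Botvinnik, Ebert and Wraith \cite{BEW} proved that $\Riem^{\pRc}(W_g^{2n})$ has rational cohomology in some positive degree, where $W_g^{2n}=\sharp^g(S^n\times S^n)$ and both $g$ and $n\not\equiv3\pmod 4$ are large. Elements of infinite order in higher homotopy groups were later found for many manifolds \cite{KKRW,FR,MS}. All these results rest on the Dirac operator, and their proofs apply to $\Riem^{\psc}(M)$ just as well. The Seiberg--Witten methods available in dimension four \cite{Ruberman} also see only the scalar curvature.

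The argument of \cite{BEW} starts from an $M$-bundle with a nonzero tautological $\hat A$-class. Such a bundle has no fibrewise psc metric, and the resulting kernel in cohomology forces $\Riem^{\pRc}(M)$ to be nontrivial. We follow the same plan. To learn something about the map \eqref{eq:inclusion}, however, we need a bundle which \emph{does} have a fibrewise psc metric, and so an obstruction of a different kind. We find one in dimension four.

\begin{defn}
A closed $4$-manifold is \emph{standard} if it is $S^4$ or a connected sum of copies of $S^2\times S^2$, $\CP^2$ and $\overline{\CP}{}^2$.
\end{defn}

Every standard manifold has a Ricci positive metric, by Sha and Yang \cite{SY1,SY2}; see also Perelman \cite{Perelman}. Our main result is the following.

\begin{MainThm}\label{mainthm}
For each $\epsilon>0$ there is a number $g_0$ with the following property. Let $M=N\sharp W_g^4$ with $N$ standard, and put $b=b_2(M)$ and $k=2^{b^2+b}$. Assume that $g\geq g_0$ and $g\geq\epsilon b$. Then
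\begin{enumerate}
\item[{\rm(1)}] The inclusion $\Riem^{\pRc}(M)\to\Riem^{\psc}(M)$ is not a weak homotopy equivalence. More precisely,
\[
H^j(\Riem^{\psc}(M),\Riem^{\pRc}(M);\F_2)\neq0\quad\text{for some }0\leq j\leq k.
\]
\item[{\rm(2)}] There is a smooth $M$-bundle over $\RP^k\times\RP^k\times\RP^k$ which admits a fibrewise metric of positive scalar curvature, but no fibrewise metric of nonnegative Ricci curvature.
\end{enumerate}
\end{MainThm}

We know of no earlier example in the literature of either phenomenon with $M$ simply connected. Four is the lowest possible dimension. On $S^2$ the two spaces agree, and on $S^3$ both are contractible \cite{Hamilton,Hatcher,BK}.

Wall's stable classification of $4$-manifolds gives the following consequence.

\begin{corollary}\label{cor}
Let $N$ be a closed simply connected smooth $4$-manifold which is not spin or has signature zero. For all sufficiently large $g$, the manifold $M=N\sharp W_g^4$ has a Ricci positive metric and satisfies both conclusions of Theorem \ref{mainthm}. In particular, this holds for $M=W_g^4$.
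\end{corollary}

The assumption on $N$ is necessary: if $N$ is spin with nonzero signature, then $\Riem^{\psc}(N\sharp W_g^4)$ is empty by the Lichnerowicz theorem. Our proof does not decide whether \eqref{eq:inclusion} fails to be injective or fails to be surjective on homotopy groups, and it says nothing about dimensions five and higher.

Here is the idea. The Margulis lemma of Kapovitch and Wilking \cite{KW} bounds the local first homology of a manifold of nonnegative Ricci curvature, at every point and every scale. As a result, two-dimensional cycles can be cut into pieces, up to errors of bounded rank. In dimension four, this splits the intersection form approximately into small pieces. If a finite group $G$ acts on $M$, the pieces can be chosen to be $G$-submodules, provided that a certain \emph{finite} list of numbers attached to the metric is $G$-invariant. The metric itself need not be invariant. For $G=(\Z/2)^3$, a Borsuk--Ulam argument finds such a metric in any sufficiently large equivariant family. On the other hand, equivariant surgery along an expanding graph produces a $G$-action with an invariant psc metric whose second homology has no such splitting.

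Several ingredients have precedents. Estimating the rank of the map in homology between nested sets goes back to Gromov \cite{Gromov}. The combination of \cite{KW} with a covering argument in Lemma \ref{lem:H1} is also used, for annuli, in \cite{Betti}. Our selection of balls is in the spirit of Korevaar's decomposition method \cite{Korevaar}. The filtrations in Definition \ref{def:filtration} are related to Elek's hyperfinite modules \cite{Elek}, and Eckert \cite{Eckert} used dimension expanders to obstruct hyperfiniteness. The leading term argument in Lemma \ref{lem:expander} is due to Dvir and Shpilka \cite{DS}. The encoding of linear operators by systems of subspaces behind Lemma \ref{lem:extract} is a standard device in representation theory.

\section{Proofs}

All homology and cohomology groups have coefficients in $\F:=\F_2$. All modules are finite-dimensional, and $\End$ denotes $\F$-linear endomorphisms. We denote metrics by $h$ and open metric balls by $B(x,r)$. A group acting on $M$ acts on $\Riem(M)$ by push-forward.

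\subsection{The detection theorem}

\begin{defn}\label{def:filtration}
Let $G$ be a finite group, and let $V$ be an $\F G$-module with an invariant nondegenerate symmetric bilinear form. An \emph{$(s,w)$-filtration} of $V$ is a chain of submodules $0=V_0\subset V_1\subset\dots\subset V_m=V$ such that, for all $j$,
\[
\dim(V_j/V_{j-1})\leq s\qquad\text{and}\qquad\dim(V_j\cap V_j^\perp)\leq w.
\]
\end{defn}

We apply this to the second homology of a $4$-manifold with its intersection form.

\begin{theorem}\label{thm:detection}
Let $G$ be an elementary abelian $2$-group and let $\delta>0$. There is a constant $C=C(G,\delta)$ with the following property. Let $G$ act smoothly on a closed connected $4$-manifold $M$, and assume that
\begin{enumerate}
\item[{\rm(1)}] $b:=\dim H_2(M)\geq C$, and
\item[{\rm(2)}] $H_2(M)$ has no $(\delta b,Cb^{4/5})$-filtration.
\end{enumerate}
Then, for some $q\leq2^{b^2+b}$, the homomorphism
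\[
H^q(BG)\longrightarrow H^q(EG\times_G\Riem^{\nnRc}(M))
\]
is not injective.
\end{theorem}

We first define the finite list of numbers mentioned in the introduction. Put $V=H_2(M)$. For an open set $U\subset M$, let
\[
I(U):=\operatorname{im}(H_2(U)\to V).
\]
Given a metric $h$ and a linear subspace $Z\subset V$, define functions on $M$ by
\[
\phi_Z^h(x):=\inf\{r>0\mid Z\subset I(B(x,r))\},\qquad f_Z^h(x):=\min_{\gamma\in G}\phi_{\gamma Z}^h(x).
\]
They are finite and $1$-Lipschitz with respect to $h$. For $z\in V$, put
\[
\tau^h(Z,z):=\inf\{t>0\mid z\in I(\{f_Z^h<t\})\}.
\]
Since cycles have compact support, we have for all $t>0$
\begin{equation}\label{eq:sublevel}
I(\{f_Z^h<t\})=\{z\in V\mid\tau^h(Z,z)<t\}.
\end{equation}
We call $h$ \emph{balanced} if $\tau^h(Z,\gamma z)=\tau^h(Z,z)$ for all $Z$, $z$ and $\gamma\in G$. In that case all the subspaces \eqref{eq:sublevel} are $G$-submodules, although the sets $\{f_Z^h<t\}$ need not be invariant.

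The geometric part of Theorem \ref{thm:detection} is the next statement, which we prove in Section \ref{sec:local}.

\begin{proposition}\label{prop:filtration}
Given a finite group $G$ and $\delta>0$, there is a constant $C$ with the following property. Let $G$ act smoothly on a closed connected $4$-manifold $M$ with $b=\dim H_2(M)\geq C$. If $M$ has a balanced metric of nonnegative Ricci curvature, then $H_2(M)$ has a $(\delta b,Cb^{4/5})$-filtration.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:detection}]
Let $\mathcal Z$ be the set of linear subspaces of $V$. It has at most $2^{b^2}$ elements. Let $G$ act on $\mathcal Z\times V$ through the second factor only, and let $E$ be the real permutation representation of functions on this set. Then $\dim E\leq2^{b^2+b}$. Consider the map
\[
\tau:\Riem(M)\to E,\qquad h\mapsto\tau^h.
\]
If $h'\leq\lambda^2h$, then $B_h(x,r)\subset B_{h'}(x,\lambda r)$. Hence $f_Z^{h'}\leq\lambda f_Z^h$, and so $\tau^{h'}\leq\lambda\tau^h$. Applying this in both directions shows that $\tau$ is continuous.

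For $\gamma\in G$ we have $\phi_{\gamma Z}^{\gamma h}(\gamma x)=\phi_Z^h(x)$. Taking the minimum over the orbit of $Z$ gives $f_Z^{\gamma h}(\gamma x)=f_Z^h(x)$, and therefore $\tau^{\gamma h}(Z,\gamma z)=\tau^h(Z,z)$. Thus $\tau$ is equivariant.

A metric $h$ is balanced exactly when $\tau^h\in E^G$. Take $C$ from Proposition \ref{prop:filtration}. By our hypotheses, no metric in $\Riem^{\nnRc}(M)$ is balanced. So $\tau$ induces an equivariant map without zeros
\[
\Riem^{\nnRc}(M)\to E/E^G.
\]
The representation $E/E^G$ is a sum of $q\leq2^{b^2+b}$ nontrivial real characters. Its top Stiefel--Whitney class in $H^q(BG)$ is a product of nonzero linear forms in the polynomial ring $H^*(BG)$, and is therefore nonzero. The pullback of the associated vector bundle to $EG\times_G\Riem^{\nnRc}(M)$ has a nowhere vanishing section, so this class pulls back to zero.
\end{proof}

\subsection{Localizing the second homology}\label{sec:local}

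In this subsection, $M$ is a closed connected $4$-manifold with a fixed metric of nonnegative Ricci curvature. The curvature assumption enters through two facts. The first follows from the Bishop--Gromov inequality: for $0<\eta\leq r$,
\begin{equation}\label{eq:packing}
\text{an $\eta$-separated subset of a ball of radius $r$ has at most $(5r/\eta)^4$ points.}
\end{equation}
The second comes from the generalized Margulis lemma.

\begin{theorem}[Kapovitch, Wilking {\cite[Theorem 1]{KW}}]\label{thm:KW}
For each $n$ there are constants $C(n)$ and $\varepsilon(n)\in(0,1)$ as follows. If a complete Riemannian $n$-manifold satisfies $\mathrm{Ric}>-(n-1)$ on $B(x,1)$, then the image of $\pi_1(B(x,\varepsilon(n)),x)\to\pi_1(B(x,1),x)$ has a nilpotent subgroup of index at most $C(n)$ which is generated by at most $n$ elements.
\end{theorem}

In particular, that image is generated by at most $n+C(n)$ elements. Our curvature assumption is invariant under scaling, so there are absolute constants $\varepsilon_0\in(0,1)$ and $C_0$ with
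\begin{equation}\label{eq:margulis}
\rank\bigl(H_1(B(x,\varepsilon_0r))\to H_1(B(x,r))\bigr)\leq C_0\quad\text{for all }x\in M,\ r>0.
\end{equation}

We write $U^\rho$ for the open $\rho$-neighbourhood of a set $U\subset M$.

\begin{lemma}\label{lem:H1}
There is an absolute constant $C_1$ such that the following holds. If the open set $U$ is contained in a union of $l$ balls of radius $r$, and $0<\rho\leq r$, then $H_1(U)\to H_1(U^\rho)$ has rank at most $C_1l(r/\rho)^4$.
\end{lemma}

\begin{proof}
Put $\eta=\varepsilon_0\rho/3$ and choose a maximal $\eta$-separated subset $S\subset U$. By \eqref{eq:packing}, $|S|\leq l(5r/\eta)^4$. Let $\Theta$ be the graph with vertex set $S$ in which distinct points at distance less than $3\eta$ are joined by an edge. Again by \eqref{eq:packing}, it has at most $15^4|S|$ edges. Map $\Theta$ to $U^\rho$ by sending each edge to a minimal geodesic.

Subdivide a loop in $U$ into arcs of diameter less than $\eta$. Join each subdivision point to a point of $S$ by a geodesic of length less than $\eta$. This expresses the class of the loop in $H_1(U^\rho)$ as the sum of a class from $H_1(\Theta)$ and of classes of loops each lying in some ball $B(y,3\eta)=B(y,\varepsilon_0\rho)$ with $y\in S$. Since $B(y,\rho)\subset U^\rho$, the latter classes span a subspace of dimension at most $C_0|S|$, by \eqref{eq:margulis}. The rank is thus at most $(15^4+C_0)|S|$.
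\end{proof}

For subspaces $X,Y\subset V$, write $X\subset_cY$ if $\dim((X+Y)/Y)\leq c$. Such relations can be composed and summed, and the errors $c$ add up.

\begin{lemma}\label{lem:cut}
Let $U,l,r,\rho$ be as in Lemma \ref{lem:H1}, and let $U'\subset M$ be any open set. Then
\[
I(U\cup U')\subset_cI(U^\rho)+I((U')^\rho),\qquad c=C_1l(r/\rho)^4.
\]
\end{lemma}

\begin{proof}
Consider the Mayer--Vietoris boundary map followed by inclusion,
\[
H_2(U\cup U')\to H_1(U\cap U')\to H_1(U^\rho\cap(U')^\rho).
\]
The second map factors through $H_1((U\cap U')^\rho)$, so the composition has rank at most $c$ by Lemma \ref{lem:H1}. If a class lies in its kernel, then its image in $H_2(U^\rho\cup(U')^\rho)$ comes from $H_2(U^\rho)\oplus H_2((U')^\rho)$.
\end{proof}

\begin{lemma}\label{lem:balls}
For each $l$ there is a constant $C_2=C_2(l)\geq1$ such that the following statements hold for all $r>0$.
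\begin{enumerate}
\item[{\rm(1)}] If the open set $U$ lies in a union of $l$ balls of radius $15r$, then there are at most $C_2$ balls $B_a$ of radius $r/2$ with $I(U)\subset_{C_2}\sum_aI(B_a)$.
\item[{\rm(2)}] If $Z\subset V$ is a subspace with $\dim Z>C_2$, then $\{\phi_Z<3r\}$ lies in a ball of radius $15r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:packing}, we can cover $U$ by balls $B(y_a,r/4)$, $1\leq a\leq\Lambda$, where $1\leq\Lambda\leq300^4l$. Put $\rho=r/(4\Lambda)$ and $U_i=\bigcup_{a\geq i}B(y_a,r/4+(i-1)\rho)$. Lemma \ref{lem:cut} gives
\[
I(U_i)\subset_cI(B(y_i,r/2))+I(U_{i+1}),\qquad c=C_1(2\Lambda)^4.
\]
Since $U\subset U_1$ and $U_{\Lambda+1}=\emptyset$, the claim follows by composing these relations.

(2) Put $t=3r$. Suppose that $\phi_Z(x)<t$, $\phi_Z(y)<t$ and $\dist(x,y)\geq5t$. Apply Lemma \ref{lem:cut} with $U=B(x,3t)$, $U'=\{\dist(x,\cdot)>2t\}$ and $\rho=t$. We find that
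\[
I(B(x,4t))+I(\{\dist(x,\cdot)>t\})
\]
has codimension at most $81C_1$ in $V$. Classes carried by disjoint open sets have intersection number zero. Hence $Z\subset I(B(y,t))$ is orthogonal to the first summand, and $Z\subset I(B(x,t))$ is orthogonal to the second. The intersection form is nondegenerate, so $\dim Z\leq81C_1$. It suffices to take $C_2\geq81C_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:filtration}]
Fix a balanced metric of nonnegative Ricci curvature. Put
\[
l=|G|,\quad C_2=C_2(l),\quad s=\frac{\delta b}{2C_2},\quad m_0=\frac{2C_2}{\delta}+1,\quad L=\lceil b^{1/5}\rceil.
\]
By taking $C$ large, we may assume that $s>C_2$.

\emph{Construction of the filtration.} Start with $V_0=0$, and suppose that the submodule $V_{j-1}$ has been defined. If its codimension is less than $s$, put $V_j=V$ and $m=j$, and stop.

Otherwise, call a ball $B$ \emph{heavy} if $\dim((I(B)+V_{j-1})/V_{j-1})\geq s$. Balls which fill $M$ are heavy, and balls of radius below the injectivity radius are not. Define $r_j>0$ by requiring $\frac23r_j$ to be the infimum of the radii of heavy balls. Then there is a heavy ball $B_j$ of radius $r_j$, and there is none of radius $r_j/2$. A ball which is heavy at one stage was heavy at all earlier stages, so
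\begin{equation}\label{eq:monotone}
r_1\leq r_2\leq\cdots\leq r_j.
\end{equation}
Put $Z_j=I(B_j)$ and $f_j=f_{Z_j}$. We have $B_j\subset\{f_j<2r_j\}$. Since $\dim Z_j\geq s>C_2$, Lemma \ref{lem:balls}(2) applies to each $\gamma Z_j$, and shows that
\begin{equation}\label{eq:small}
\{f_j<3r_j\}\text{ lies in a union of $l$ balls of radius }15r_j.
\end{equation}
Divide $[2r_j,3r_j]$ into $L$ intervals of length $\theta_j=r_j/L$. The dimension of $I(\{f_j<t\})$ is nondecreasing in $t$ and at most $b$. So one of these intervals, say $[t_j,t_j+\theta_j]$, satisfies
\begin{equation}\label{eq:shell}
I(\{f_j<t_j+\theta_j\})\subset_{b/L}I(\{f_j<t_j\}).
\end{equation}
Define
\[
V_j:=V_{j-1}+I(\{f_j<t_j\}).
\]
This is a submodule because the metric is balanced.

\emph{The size of the steps.} As $V_j$ contains $Z_j$, we have $\dim(V_j/V_{j-1})\geq s$. The process therefore stops with $m\leq b/s+1=m_0$. No ball of radius $r_j/2$ is heavy at stage $j$, so \eqref{eq:small} and Lemma \ref{lem:balls}(1) give
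\[
\dim(V_j/V_{j-1})\leq C_2s+C_2\leq\delta b.
\]
The last step has dimension less than $s\leq\delta b$.

\emph{The size of $V_j\cap V_j^\perp$.} This space is zero for $j=0$ and $j=m$, so fix $0<j<m$. We cut along the functions $f_j,f_{j-1},\dots,f_1$, beginning with the largest scale. Put $\rho_i=\theta_i/(4m_0)$ and $\Omega_j=M$. For $i=j,j-1,\dots,1$, define
\[
U_i=\{f_i<t_i+\tfrac34\theta_i\},\qquad U_i'=\Omega_i\cap\{f_i>t_i+\tfrac12\theta_i\},\qquad\Omega_{i-1}=(U_i')^{\rho_i}.
\]
Then $\Omega_i\subset U_i\cup U_i'$. As $f_i$ is $1$-Lipschitz, $U_i^{\rho_i}\subset\{f_i<t_i+\theta_i\}$. By \eqref{eq:small} and Lemma \ref{lem:cut},
\[
I(\Omega_i)\subset_cI(\{f_i<t_i+\theta_i\})+I(\Omega_{i-1}),\qquad c=C_1l(60m_0L)^4.
\]
Composing these relations and using \eqref{eq:shell}, we obtain
\begin{equation}\label{eq:codim}
V\subset_wV_j+I(\Omega_0),\qquad w=m_0(c+b/L).
\end{equation}
For each $i\leq j$, the set $\Omega_0$ lies in the $(\rho_1+\dots+\rho_i)$-neighbourhood of $U_i'$. By \eqref{eq:monotone}, this sum is at most $m_0\rho_i=\theta_i/4$. Hence $\Omega_0$ is disjoint from $\{f_i<t_i\}$ for all $i\leq j$, which implies $I(\Omega_0)\subset V_j^\perp$. Now \eqref{eq:codim} and nondegeneracy give
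\[
\dim(V_j\cap V_j^\perp)=\operatorname{codim}(V_j+V_j^\perp)\leq w.
\]
By the choice of $L$, we have $w\leq Cb^{4/5}$ for a constant $C$ depending only on $l$ and $\delta$.
\end{proof}

\subsection{Modules without filtrations}

From now on, $G\cong(\Z/2)^3$ is the group of diagonal matrices in $SO(4)$. Let $\gamma_1,\dots,\gamma_6$ be its elements other than $\pm1$. Each of them fixes a coordinate plane in $\R^4$.

Fix $d\geq1$. Let $\Sigma=\{0,1\}^d$ be the set of binary words of length $d$, and let $K$ be the $\F$-vector space with basis $\Sigma$. Define four endomorphisms of $K$:
\begin{itemize}
\item $T_3$ is the identity;
\item $T_4$ shifts the letters of a word cyclically;
\item $T_5$ changes an initial letter $0$ to $1$, and kills the words beginning with $1$;
\item $T_6$ changes an initial letter $1$ to $0$, and kills the words beginning with $0$.
\end{itemize}

\begin{lemma}\label{lem:expander}
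If $R\in\End(K)$ satisfies $\rank[R,T_i]\leq c$ for $i=4,5,6$, then
\[
\rank R\leq4d^2c\qquad\text{or}\qquad\rank R\geq2^d-4d^2c.
\]
\end{lemma}

\begin{proof}
Order $\Sigma$ lexicographically. The leading word of a nonzero vector is the largest word occurring in it. For a subspace $U\subset K$, let $\ell(U)$ be the set of leading words of its nonzero vectors. By Gaussian elimination, $|\ell(U)|=\dim U$.

Let $U$ be the image of $R$, and put $S=\ell(U)$. Let $T$ be one of the $2d$ operators $T_4^jT_iT_4^{d-j}$ with $i\in\{5,6\}$ and $0\leq j<d$. It changes one specified letter in one specified direction, and kills the words for which this is impossible. Since $T$ is a product of $d+1$ of the $T_i$, we have $\rank[R,T]\leq(d+1)c$. Hence
\[
\dim(U+TU)\leq\dim U+(d+1)c.
\]
The map $T$ is strictly increasing on the words it does not kill. So if $\omega$ is the leading word of $u\in U$ and $T\omega\neq0$, then $T\omega$ is the leading word of $Tu$, and thus lies in $\ell(U+TU)\supset S$. It follows that $T$ sends at most $(d+1)c$ words of $S$ to words outside $S$. Regard $\Sigma$ as the vertex set of the $d$-cube. Summing over $T$, we see that at most $2d(d+1)c\leq4d^2c$ edges lead from $S$ to its complement.

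On the other hand, join each word of $S$ to each word outside $S$ by correcting letters from left to right. A directed edge lies on at most $2^{d-1}$ of these paths. The number of edges leaving $S$ is therefore at least
\[
|S|(2^d-|S|)/2^{d-1}\geq\min\{|S|,2^d-|S|\}.
\]
Since $|S|=\rank R$, the lemma follows.
\end{proof}

We now encode the operators $T_i$ in an $\F G$-module. Let $G$ act trivially on $K$, and put
\[
P=\bigoplus_{i=1}^6P_i,\qquad P_i=\F[G/\langle\gamma_i\rangle]\otimes K.
\]
Let $\alpha_i:P\to K$ be the projection to $P_i$ followed by the augmentation. Define $J_d\subset P$ to be the submodule cut out by the two equations
\begin{equation}\label{eq:J}
\alpha_1x=\sum_{i=3}^6\alpha_ix,\qquad\alpha_2x=\sum_{i=3}^6T_i\alpha_ix.
\end{equation}
The map $(\alpha_1,\dots,\alpha_6):P\to K^6$ is onto, so $\dim J_d=24\cdot2^d-2\cdot2^d=22\cdot2^d$.

We say that a linear endomorphism $p$ of an $\F G$-module is \emph{$c$-equivariant} if $\rank[p,\gamma]\leq c$ for all $\gamma\in G$.

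\begin{lemma}\label{lem:extract}
There are a constant $A\geq1$, independent of $d$, and a linear map $\Phi:\End(J_d)\to\End(K)$ such that
\begin{enumerate}
\item[{\rm(1)}] $\Phi(1)=1$, and $\rank\Phi(p)\leq\rank p$ for all $p$;
\item[{\rm(2)}] if $p$ is $c$-equivariant, then $\rank[\Phi(p),T_i]\leq Ac$ for $i=4,5,6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $J=J_d$, and restrict the maps $\alpha_i$ to $J$. For $3\leq i\leq6$, choose a linear map $\beta_i:K\to J$ with
\[
\alpha_1\beta_i=\alpha_i\beta_i=1,\qquad\alpha_2\beta_i=T_i,\qquad\alpha_j\beta_i=0\text{ for all other }j.
\]
This is possible since these values satisfy \eqref{eq:J}. Put $\beta_1=\beta_2=\beta_3$. Then $\alpha_i\beta_i=1$ for all six indices. For $p\in\End(J)$, let $p_i=\alpha_ip\beta_i$, and define $\Phi(p)=p_1$. Property (1) is clear.

To prove (2), we first describe $\ker\alpha_i$ in terms of the module structure. Fix $i$, choose a subgroup $H\subset G$ of order four not containing $\gamma_i$, and let $\nu\in\F G$ be the sum of its elements. We claim that
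\begin{equation}\label{eq:kernel}
\ker\alpha_i=\{x\in J\mid\nu x\in(1+\gamma_i)J\}.
\end{equation}
Let $n_j\in\F[G/\langle\gamma_j\rangle]$ be the sum of the four cosets. The $P_j$-component of $\nu x$ is zero if $\gamma_j\in H$, and is $n_j\otimes\alpha_jx$ otherwise. In particular, the $P_i$-component is $n_i\otimes\alpha_ix$. As $1+\gamma_i$ kills $P_i$, this proves the inclusion $\supset$.

For the other inclusion, it suffices to show that $n_j\otimes K\subset(1+\gamma_i)J$ when $j\neq i$. Extend $\gamma_i,\gamma_j$ to a basis $\gamma_i,\gamma_j,\gamma$ of $G$, and let $e$ be the trivial coset of $\langle\gamma_j\rangle$. For $u\in K$, the vector $(1+\gamma)e\otimes u$ has augmentation zero and so lies in $J$. Multiplying it by $1+\gamma_i$ gives $n_j\otimes u$. This proves \eqref{eq:kernel}.

Now let $p$ be $c$-equivariant. By \eqref{eq:kernel}, there is a linear map $\lambda:\ker\alpha_i\to J$ with $\nu x=(1+\gamma_i)\lambda x$. For $x\in\ker\alpha_i$, we have
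\[
\nu px=(1+\gamma_i)p\lambda x+[p,\nu]x+[p,\gamma_i]\lambda x.
\]
The last two terms vanish on a subspace of codimension at most $5c$ in $\ker\alpha_i$. On that subspace $\alpha_ipx=0$, again by \eqref{eq:kernel}. Since $1-\beta_i\alpha_i$ takes values in $\ker\alpha_i$, we conclude that
\[
\rank(\alpha_ip-p_i\alpha_i)=\rank\bigl(\alpha_ip(1-\beta_i\alpha_i)\bigr)\leq5c.
\]

Write $\approx$ for equality of linear maps up to an error whose rank is at most an absolute constant times $c$. We have shown that $\alpha_jp\approx p_j\alpha_j$ for all $j$. Substituting $x=p\beta_iu$ in \eqref{eq:J} therefore gives
\[
p_1\approx p_i\quad\text{and}\quad p_2T_i\approx T_ip_i\qquad(3\leq i\leq6).
\]
The case $i=3$ shows that $p_2\approx p_1$. Hence $p_1T_i\approx T_ip_1$ for $i=4,5,6$, which is (2).
\end{proof}

By a \emph{syzygy} of $J_d$ we mean the kernel of a surjection from a free $\F G$-module onto $J_d$.

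\begin{proposition}\label{prop:nofiltration}
Let $V$ be an $\F G$-module with an invariant nondegenerate symmetric bilinear form. Suppose that, as a module, $V$ has a direct summand which is a syzygy of $J_d$. Then $V$ has no $(s,w)$-filtration with
\[
s\leq\frac{2^d}{32}\qquad\text{and}\qquad w\leq\frac{2^d}{224Ad^2}.
\]
\end{proposition}

\begin{proof}
Let $0\to Y\to F\to J_d\to0$ be exact, where $F$ is free and $Y$ is a summand of $V$. Let $Q$ be the $7$-dimensional quotient of $\F G$ by its line of invariants. There is a second exact sequence
\[
0\to Y\to Y\otimes\F G\to Y\otimes Q\to0,
\]
whose middle term is free. Free $\F G$-modules are injective, so Schanuel's lemma gives
\[
J_d\oplus(Y\otimes\F G)\cong(Y\otimes Q)\oplus F.
\]
The module $\F G$ is indecomposable. It is not a summand of $J_d$, because the sum of all elements of $G$ kills $P$. By the Krull--Schmidt theorem, $J_d$ is a summand of $Y\otimes Q$, and hence of $V\otimes Q$.

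Choose module maps $\iota:J_d\to V\otimes Q$ and $\kappa:V\otimes Q\to J_d$ with $\kappa\iota=1$, and define the linear map
\[
\Psi:\End(V)\to\End(K),\qquad\Psi(p)=\Phi(\kappa(p\otimes1)\iota).
\]
Then $\Psi(1)=1$ and $\rank\Psi(p)\leq7\rank p$. If $p$ is $c$-equivariant, then $\kappa(p\otimes1)\iota$ is $7c$-equivariant. In that case Lemmas \ref{lem:extract} and \ref{lem:expander} show that
\begin{equation}\label{eq:gap}
\rank\Psi(p)\leq28Ad^2c\qquad\text{or}\qquad\rank\Psi(p)\geq2^d-28Ad^2c.
\end{equation}

Suppose that $V_0\subset\dots\subset V_m$ is an $(s,w)$-filtration with the stated bounds. Let $V_j'$ be a linear complement of $V_j\cap V_j^\perp$ in $V_j^\perp$. Then $V_j\cap V_j'=0$, and $V_j\oplus V_j'$ has codimension at most $w$ in $V$. Choose $\pi_j\in\End(V)$ which is the identity on $V_j$ and zero on $V_j'$. Note that $\pi_0=0$ and $\pi_m=1$.

Both $V_j$ and $V_j^\perp$ are submodules. The commutator $[\pi_j,\gamma]$ thus vanishes on $V_j\oplus(V_j'\cap\gamma^{-1}V_j')$, and this subspace has codimension at most $2w$ in $V$. So $\pi_j$ is $2w$-equivariant. By \eqref{eq:gap}, the rank of each $\Psi(\pi_j)$ is either at most $\frac14 2^d$ or at least $\frac34 2^d$.

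The difference $\pi_j-\pi_{j-1}$ vanishes on $V_{j-1}\oplus(V_j'\cap V_{j-1}')$. Since $V_j'\subset V_{j-1}^\perp$, this subspace has codimension at most $s+2w$ in $V$. Hence the ranks of $\Psi(\pi_j)$ and $\Psi(\pi_{j-1})$ differ by at most $7(s+2w)<\frac12 2^d$. These ranks therefore cannot pass from $0$ at $j=0$ to $2^d$ at $j=m$. This is a contradiction.
\end{proof}

\subsection{An action on $W_g^4$ and its homology}

It remains to realize a syzygy of $J_d$ by an action which preserves a psc metric. We use the equivariant form of the Gromov--Lawson and Schoen--Yau surgery theorem.

\begin{theorem}[B\'erard Bergery; see {\cite[Theorem 2]{Hanke}}]\label{thm:surgery}
Let $M$ be a $G$-manifold with an invariant psc metric. Let $E,E'$ be orthogonal representations of a subgroup $H\subset G$, with $\dim E'\geq3$. Then the result of surgery on an equivariant embedding $G\times_H(S(E)\times D(E'))\to M$ of codimension zero has an invariant psc metric.
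\end{theorem}

\begin{lemma}\label{lem:action}
Let $d\geq1$, let $N$ be standard, and let $g\geq154\cdot2^d$. There is a smooth action of $G$ on $M=N\sharp W_g^4$ which preserves a psc metric, and for which $H_2(M)$ has a syzygy of $J_d$ as a direct summand.
\end{lemma}

\begin{proof}
\emph{The graph.} Let $\Gamma$ have one vertex $*$, and two vertices $\omega',\omega''$ for each $\omega\in\Sigma$. For each $\omega$, it has one edge of each of the colours $1,\dots,6$. The edge of colour $1$ joins $\omega'$ to $*$, and that of colour $2$ joins $\omega''$ to $*$. For $i\geq3$, the edge of colour $i$ joins $\omega'$ to $(T_i\omega)''$, or to $*$ if $T_i\omega=0$. The graph is connected, and its space of $1$-chains is $K^6$. A chain $(u_1,\dots,u_6)$ is a cycle if and only if its boundary vanishes at all vertices other than $*$, that is, if and only if
\begin{equation}\label{eq:cycles}
u_1=\sum_{i=3}^6u_i,\qquad u_2=\sum_{i=3}^6T_iu_i.
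\end{equation}

\emph{The $1$-handles.} The group $G/\langle\gamma_i\rangle$ freely permutes the four open quadrants of the plane in $\R^4$ fixed by $\gamma_i$. Select one of these quadrants. In it, choose disjoint embedded arcs, one for each edge of colour $i$, which meet the unit disc $D^4$ orthogonally at their endpoints and nowhere else. Thickening the arcs and their translates gives disjoint orbits of $1$-handles $G\times_{\langle\gamma_i\rangle}(D^1\times D^3)$, attached to $D^4$ inside $\R^4$.

Now take a separate copy $D_v$ of the $G$-disc $D^4$ for each vertex $v$ of $\Gamma$. For an edge joining $v$ to $w$, attach the corresponding orbit of handles by the same attaching maps as before, but with one orbit of feet on $D_v$ and the other on $D_w$. The result is a connected $G$-manifold $X_1$ with an equivariant immersion into $\R^4$. The immersion gives $X_1$ an invariant orientation, and a spin structure which is invariant up to isomorphism.

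The $1$-handles span the module $P$, and the cellular boundary map is $(\alpha_1,\dots,\alpha_6)$ followed by the boundary map of $\Gamma$. Comparing \eqref{eq:J} with \eqref{eq:cycles}, we get $H_1(X_1)\cong J_d$. Forgetting the action, $X_1$ is a boundary connected sum of $n=22\cdot2^d$ copies of $S^1\times D^3$.

\emph{The $2$-handles.} Take the $n$ standard circles $S^1\times\{\mathrm{pt}\}$ in $\partial X_1\cong\sharp^n(S^1\times S^2)$. The points of $\partial X_1$ with nontrivial stabilizer form a finite union of $1$-dimensional submanifolds. After a small isotopy, our circles lie in the free part and project to disjoint embedded circles in its quotient $3$-manifold. Their $8n$ translates are then disjoint.

Frame each of the $n$ circles so that the spin structure extends over a $2$-handle attached to it, and transport the framings by $G$. Attaching all $8n$ handles gives a simply connected $G$-manifold $X$. It is spin, because the spin structure of $X_1$ is invariant up to isomorphism. The homology sequence of $(X,X_1)$ reads
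\[
0\to H_2(X)\to(\F G)^n\to J_d\to0,
\]
so $H_2(X)$ is a syzygy of $J_d$.

\emph{The double.} Let $M_0=\partial(X\times[0,1])$, with trivial action on the interval and with corners smoothed. It retracts equivariantly onto a copy of $X$, so $H_2(X)$ is a direct summand of $H_2(M_0)$. The action is effective, preserves the orientation, and fixes the centres of the discs $D_v\times\{0\}$.

The $5$-manifold $X\times[0,1]$ has handles of index $0$, $1$ and $2$. Thus $M_0$ arises from a disjoint union of round $4$-spheres with linear actions by equivariant surgeries of codimension $4$ and $3$. By Theorem \ref{thm:surgery}, it has an invariant psc metric.

To identify $M_0$, forget the action. The $2$-handles on the $n$ standard circles cancel the $1$-handles of $\natural^n(S^1\times D^4)$. Hence $X\times[0,1]$ is obtained from $D^5$ by attaching $7n$ two-handles. Every link of circles in $S^4$ is trivial, and the spin condition forces the untwisted framings. Therefore $M_0\cong W_{7n}^4$, and $7n=154\cdot2^d$.

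\emph{The remaining summands.} In affine coordinates, the maps
\[
(z_1,z_2)\mapsto(-z_1,z_2),\quad(z_1,-z_2),\quad(\bar z_1,\bar z_2)
\]
generate effective orientation-preserving actions of $(\Z/2)^3$ on $\CP^1\times\CP^1$, $\CP^2$ and $\overline{\CP}{}^2$. Each of these actions preserves the usual psc metric and has at least two fixed points.

By simultaneous diagonalization, any two faithful representations $G\to SO(4)$ become isomorphic after composing one of them with an automorphism of $G$. The isomorphism can be chosen to reverse orientation, since a coordinate reflection commutes with $G$. We can therefore form the equivariant connected sum of $M_0$ with any of the three manifolds at fixed points. The sum still has a fixed point, so we can repeat this until we reach $N\sharp W_g^4$. By Theorem \ref{thm:surgery}, the result has an invariant psc metric. Its second homology contains $H_2(M_0)$, and hence $H_2(X)$, as a direct summand.
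\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Put $\delta=\epsilon/10^4$, and let $C=C(G,\delta)$ be as in Theorem \ref{thm:detection}. Let $d$ be the largest integer with $154\cdot2^d\leq g$. Then $2^d>g/308\geq\epsilon b/308$, so $\delta b\leq2^d/32$. If $g_0$ is large enough in terms of $\epsilon$, we also have $d\geq1$, $b\geq2g\geq C$, and
\[
Cb^{4/5}\leq C(308/\epsilon)^{4/5}\,2^{4d/5}\leq\frac{2^d}{224Ad^2}.
\]
Give $M$ the action and the invariant psc metric $h_0$ from Lemma \ref{lem:action}. As $M$ is simply connected, $\dim H_2(M)=b$. By Proposition \ref{prop:nofiltration}, $H_2(M)$ has no $(\delta b,Cb^{4/5})$-filtration. Theorem \ref{thm:detection} provides a nonzero class $e\in H^q(BG)$, with $q\leq k$, which vanishes in the equivariant cohomology $H_G^q(\Riem^{\nnRc}(M))$.

(1) The class $e$ also vanishes in $H_G^q(\Riem^{\pRc}(M))$. It is nonzero in $H_G^q(\Riem^{\psc}(M))$, as we see by restricting to the fixed point $h_0$. The exact sequence of the pair gives
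\[
H_G^q(\Riem^{\psc}(M),\Riem^{\pRc}(M))\neq0.
\]
By the relative Serre spectral sequence of the Borel construction, $H^j(\Riem^{\psc}(M),\Riem^{\pRc}(M))$ is nonzero for some $j\leq q$.

(2) Identify $G$ with $(\Z/2)^3$, and let it act on $\tilde B=S^k\times S^k\times S^k$ by the three antipodal maps. Put $B=\tilde B/G$. The metric $h_0$ defines a fibrewise psc metric on the bundle $\tilde B\times_GM\to B$. A fibrewise metric of nonnegative Ricci curvature would give a continuous equivariant map $\tilde B\to\Riem^{\nnRc}(M)$. Then $e$ would vanish in $H_G^q(\tilde B)=H^q(B)$. This is impossible, since $H^q(BG)\to H^q(B)$ is injective for $q\leq k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The integral intersection form of $N\sharp(S^2\times S^2)$ is indefinite, and it is either odd, or even of signature zero. By the classification of indefinite unimodular forms, it is the form of a standard manifold $N'$. Wall \cite{Wall} proved that closed simply connected smooth $4$-manifolds with isomorphic intersection forms become diffeomorphic after adding enough copies of $S^2\times S^2$. Hence $N\sharp W_g^4\cong N'\sharp W_{g-1}^4$ for all large $g$. This manifold is standard, so it has a Ricci positive metric. Theorem \ref{mainthm} applies to it with $\epsilon=1/3$ once $g$ is large.
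\end{proof}

\begin{remark}
The curvature assumption was used only through \eqref{eq:packing} and \eqref{eq:margulis}. Both estimates hold for metrics with $\mathrm{Ric}\geq-1$ and diameter at most $D$, with constants depending on $D$. For \eqref{eq:margulis}, one uses Theorem \ref{thm:KW} with a smaller $\varepsilon_0$ when $r\leq2D$. When $r>2D$, one uses \cite[Theorem 3]{KW}, which bounds the number of generators of $\pi_1(M)$ in terms of $D$. So if $g_0$ is also allowed to depend on $D$, the bundle in Theorem \ref{mainthm}(2) has no fibrewise metric with $\mathrm{Ric}\geq-1$ and diameter at most $D$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BK} R.~Bamler and B.~Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem{BERW} B.~Botvinnik, J.~Ebert and O.~Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature}, Invent. Math. 209 (2017), 749--835.

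\bibitem{BEW} B.~Botvinnik, J.~Ebert and D.~J.~Wraith, \emph{On the topology of the space of Ricci-positive metrics}, Proc. Amer. Math. Soc. 148 (2020), 3997--4006.

\bibitem{CSS} D.~Crowley, T.~Schick and W.~Steimle, \emph{The Gromoll filtration, Toda brackets and positive scalar curvature}, J. Topol. 11 (2018), 1077--1111.

\bibitem{DS} Z.~Dvir and A.~Shpilka, \emph{Towards dimension expanders over finite fields}, Combinatorica 31 (2011), 305--320.

\bibitem{Eckert} S.~Eckert, \emph{Hyperfinite families, amenable representation type and non-amenability of controlled wild algebras}, Dissertation, Universit\"at Bielefeld.

\bibitem{Elek} G.~Elek, \emph{Infinite dimensional representations of finite dimensional algebras and amenability}, Math. Ann. 369 (2017), 397--439.

\bibitem{Betti} \emph{First Betti number bounds under nonnegative Ricci curvature outside a compact set}, preprint, arXiv:2612.14573.

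\bibitem{FR} G.~Frenck and J.~Reinhold, \emph{Bundles with non-multiplicative $\hat A$-genus and spaces of metrics with lower curvature bounds}, arXiv:2010.04588.

\bibitem{Gromov} M.~Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981), 179--195.

\bibitem{Hamilton} R.~S.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982), 255--306.

\bibitem{Hanke} B.~Hanke, \emph{Positive scalar curvature with symmetry}, J. Reine Angew. Math. 614 (2008), 73--115.

\bibitem{Hatcher} A.~Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983), 553--607.

\bibitem{KW} V.~Kapovitch and B.~Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem{Korevaar} N.~Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. 37 (1993), 73--93.

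\bibitem{KKRW} M.~Krannich, A.~Kupers and O.~Randal-Williams, \emph{An $\mathbb{H}P^2$-bundle over $S^4$ with nontrivial $\hat A$-genus}, arXiv:2007.15062.

\bibitem{MS} S.~Mandal and A.~Sarkar, \emph{Relative smooth surgery structure sets of thickenings of the Cayley projective plane and applications}, arXiv:2607.20362.

\bibitem{Perelman} G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison Geometry, MSRI Publ. 30 (1997), 157--163.

\bibitem{Ruberman} D.~Ruberman, \emph{Positive scalar curvature, diffeomorphisms and the Seiberg--Witten invariants}, Geom. Topol. 5 (2001), 895--924.

\bibitem{SY1} J.-P.~Sha and D.~Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. 33 (1991), 127--137.

\bibitem{SY2} J.-P.~Sha and D.~Yang, \emph{Positive Ricci curvature on compact simply connected $4$-manifolds}, Proc. Sympos. Pure Math. 54, Part 3 (1993), 529--538.

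\bibitem{Wall} C.~T.~C.~Wall, \emph{On simply-connected $4$-manifolds}, J. London Math. Soc. 39 (1964), 141--149.

\bibitem{Wraith} D.~J.~Wraith, \emph{On the moduli space of positive Ricci curvature metrics on homotopy spheres}, Geom. Topol. 15 (2011), 1983--2015.

\end{thebibliography}
\end{document}
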